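\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}^2}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\Hel}{Hel}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\pr}{pr}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\begin{document}

\title[Liouville entropy of Anosov Reeb flows]{A sharp bound for the Liouville entropy of Anosov Reeb flows}
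\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that hyperbolic geodesic flows maximize the Liouville entropy among all Anosov Reeb flows of given volume on the unit tangent bundle of a closed surface. No reversibility is assumed. The result follows from a sharp inequality between the entropy and the helicity of volume-preserving Anosov flows.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Entropy at fixed volume}

Throughout the paper, $\Sigma$ is a closed connected oriented surface of Euler characteristic $\chi<0$, and $M$ is its unit tangent bundle. Metrics, forms and vector fields are $C^\infty$ unless stated otherwise.

For a negatively curved metric of area $A$ on $\Sigma$, Katok \cite{Katok} proved that the Liouville entropy $h$ and the topological entropy $h_{\mathrm{top}}$ of the geodesic flow satisfy
\begin{equation}\label{e.Katok}
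h^2A\ \le\ 2\pi|\chi|\ \le\ h_{\mathrm{top}}^2A ,
\end{equation}
and that equality on either side forces constant curvature. The following facts surround this theorem.

\begin{itemize}
\item The first inequality also follows from the Riccati equation \cite{Manning}. This method covers metrics without conjugate points \cite{FM} and applies to Anosov magnetic flows (see \cite{BP}).
\item Every pair of positive numbers that satisfies both inequalities strictly is realized by a negatively curved metric \cite{EK}.
\item For a contact Anosov flow in dimension three, the two entropies coincide only if the flow is algebraic \cite{Foulon}. The contact assumption was removed in \cite{DLVY}.
\item The second inequality extends to Finsler metrics with a worse constant, and fails with every constant for general Reeb flows \cite{AASS}.
\end{itemize}

This paper is about the first inequality.

\subsection{Anosov Reeb flows}

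The Reeb flow of a contact form $\alpha$ on $M$ preserves $\alpha\wedge d\alpha$. Let $\vol(\alpha)$ be the total volume, and let $h(\alpha)$ be the entropy of the normalized volume. For a Riemannian geodesic flow we have $\vol(\alpha)=2\pi A$, so the first inequality in \eqref{e.Katok} reads
\begin{equation}\label{e.Reeb}
h(\alpha)^2\vol(\alpha)\le 4\pi^2|\chi| .
\end{equation}

\begin{problem}\label{pr.main}
Does \eqref{e.Reeb} hold for every contact form on $M$ whose Reeb flow is Anosov? In particular, does it hold for Anosov Finsler metrics that are not reversible?
\end{problem}

The classical proofs do not apply. One of them uses a conformal change to constant curvature. The other uses that the integral of the curvature is a topological invariant, and there is no such formula for the flag curvature of a general Finsler metric. We are not aware of an earlier upper bound for the left-hand side of \eqref{e.Reeb}, sharp or not, in the generality of Problem~\ref{pr.main}.

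\subsection{Helicity}

Let $X$ be a vector field on $M$ that preserves a volume form $\Omega$. It is \emph{null-homologous} if $i_X\Omega=d\alpha$ for some $1$-form $\alpha$. Its \emph{helicity} \cite{Arnold} is then
\[
\Hel(X,\Omega)\coloneqq\int_M\alpha\wedge d\alpha=\int_M\alpha(X)\,\Omega .
\]
This number does not depend on the choice of $\alpha$, and its sign depends on the orientation of $M$. For a Reeb field with its contact volume, $|\Hel|=\vol(\alpha)$. In general the function $\alpha(X)$ may change sign, and it is not evident that the helicity is nonzero.

\subsection{Formulation of results}

We call a flow on $M$ \emph{algebraic} if, up to finite covers, it is smoothly conjugate to the geodesic flow of a closed surface of constant negative curvature. Our first theorem solves Problem~\ref{pr.main}.

\begin{theorem}\label{t.Reeb}
Every contact form $\alpha$ on $M$ with Anosov Reeb flow satisfies
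\[
h(\alpha)^2\vol(\alpha)\le 4\pi^2|\chi| .
\]
If equality holds, then there is a closed $1$-form $\kappa$ such that $\alpha+\kappa$ is a contact form with algebraic Reeb flow.
\end{theorem}

A Finsler geodesic flow is a Reeb flow whose contact volume is $2\pi$ times the Holmes--Thompson area. Hence:

\begin{corollary}\label{c.Finsler}
Let $F$ be a Finsler metric on $\Sigma$, not necessarily reversible, with Anosov geodesic flow. Then its Liouville entropy satisfies
\[
h(F)^2\area_{\mathrm{HT}}(F)\le 2\pi|\chi| .
\]
\end{corollary}

Theorem~\ref{t.Reeb} is a case of the following statement, in which no contact form is given.

\begin{theorem}\label{t.helicity}
Let $X$ be a null-homologous Anosov vector field on $M$ that preserves a volume form $\Omega$. Let $V$ be the total volume and $h$ the entropy of the normalized volume. Then
\begin{equation}\label{e.main}
(hV)^2\le 4\pi^2|\chi|\,|\Hel(X,\Omega)| .
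\end{equation}
Equality holds for all time changes of hyperbolic geodesic flows. Conversely, if equality holds, then some time change of $X$ is algebraic.
\end{theorem}

In particular, the helicity of such a flow never vanishes. There is no other relation between the two invariants:

\begin{corollary}\label{c.range}
Let $h>0$ and $H\ge0$. There is a null-homologous Anosov vector field on $M$, preserving a volume form of total volume one, with entropy $h$ and $|\Hel|=H$, if and only if $h^2\le4\pi^2|\chi|H$.
\end{corollary}

\subsection{Comments on the proofs}

By a theorem of Ghys \cite{Ghys}, $X$ is orbit equivalent to a hyperbolic geodesic flow. So the volume becomes an invariant measure of that flow, in general singular and not symmetric under $v\mapsto-v$. We prove an inequality for such measures, in three steps.

First, we write the helicity as a sum of two nonnegative terms. One is the squared $L^2$ norm of a winding function on $\Sigma$. The other counts pairs of crossing geodesics, with a weight that depends on the angle. This step interprets helicity as an average linking number, an idea due to Arnold \cite{Arnold} and developed for periodic orbits of Anosov flows in \cite{Contreras,CS}. Linking numbers of geodesics have been computed with templates in \cite{Dehornoy}, and with winding functions and Euler characteristics in \cite{DR}. Our formula is also a relative of the curvature formula for Arnold's $J^+$ invariant in \cite{LP}.

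Second, we triangulate $\Sigma$ and apply the Gauss--Bonnet formula to remove the angles. What remains is the number of crossings between geodesics that pass through an edge \emph{in the same direction}, plus a sum of squares, minus a term at the vertex.

Third, we code geodesics by their left and right turns. A random choice of turns creates crossings of exactly this kind, as it does on the Lorenz template \cite{BW}. On each edge, the resulting variational problem is the one behind the Hardy--Ramanujan asymptotics and the limit shape of random partitions \cite{Vershik}. The constant obtained in this way is slightly too large because of the vertex. It becomes sharp after passing to covers of large degree.

The closest earlier result on the entropy of general invariant measures is due to Torkaman \cite{Torkaman}. She bounds the entropy of a geodesic current in terms of its self-intersection number and the systole of the surface. The self-intersection number ignores orientations and does not determine the helicity: see Remark~\ref{r.examples}.

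\subsection{Further directions}

Our results concern unit tangent bundles only. On a $k$-fold fiberwise cover of $M$, the function $\pi-\phi$ in the proof of Lemma~\ref{l.linking} is replaced by one of period $2\pi k$, and the crossing terms are no longer all positive. We therefore make no claim for these covers, or for other $3$-manifolds. It would be interesting to know on which manifolds $h(\alpha)^2\vol(\alpha)$ is bounded among Anosov contact forms.

\subsection{Organization of the paper}

In Section~\ref{s.reduction} we define a bilinear form on invariant measures and reduce \eqref{e.main} to two propositions about it. Section~\ref{s.linking} identifies this form with the helicity. Section~\ref{s.triangulations} computes it on a triangulation, and Section~\ref{s.model} solves the one-dimensional variational problem. These are combined in Section~\ref{s.central}. Section~\ref{s.additional} treats the equality case and Corollary~\ref{c.range}.

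\section{Reduction to a central proposition}\label{s.reduction}

\subsection{Invariant measures}

Let $\nu$ be a finite invariant measure of a flow on $M$ with generator $X$. Define its \emph{total entropy} by
\[
\cE(\nu)\coloneqq\nu(M)\,h\big(\nu/\nu(M)\big).
\]
Since entropy is affine, $\cE$ is additive and homogeneous. Suppose that $S$ is a cross-section met by almost every orbit, with return map $F$ and finite flux measure $\nu_S$. Abramov's formula \cite{Abramov} states that
\begin{equation}\label{e.Abramov}
\cE(\nu)=\nu_S(S)\,h\big(F,\nu_S/\nu_S(S)\big).
\end{equation}
In particular, $\cE$ does not change under a time change that keeps the flux.

The measure $\nu$ is \emph{null-homologous} if $\int\kappa(X)\,d\nu=0$ for every closed $1$-form $\kappa$. It is \emph{diffuse} if every periodic orbit has measure zero. A \emph{link} is a finite positive combination of the time measures of periodic orbits. We also regard a link as a real $1$-cycle.

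Fix a hyperbolic metric, so that $\Sigma=\Gamma\backslash\HH$. Let $dA$ be its area form, $g_t$ its geodesic flow, and $\pr\colon M\to\Sigma$ the projection. Let $\cM_0$ be the cone of finite null-homologous $g_t$-invariant measures. The lift of $\nu\in\cM_0$ to $T^1\HH$ has the form $\hat\nu\otimes dt$, where $\hat\nu$ is a $\Gamma$-invariant Radon measure on the space of \emph{oriented} geodesics.

\subsection{The linking form}

Let $L(c)$ be the open half-plane to the left of an oriented geodesic $c$. For $\nu\in\cM_0$, define a function $w_\nu$ on $\HH$, up to an additive constant, by
\begin{equation}\label{e.w}
w_\nu(y)-w_\nu(x)=\int\big(\one_{L(c)}(y)-\one_{L(c)}(x)\big)\,d\hat\nu(c).
\end{equation}
For $\sigma\in\Gamma$, the function $w_\nu\circ\sigma-w_\nu$ is constant. Up to sign, it is the algebraic intersection number of $\sigma$ with the homology class of $\nu$, so it vanishes. Thus $w_\nu$ is a function on $\Sigma$. We normalize it by $\int w_\nu\,dA=0$ and call it the \emph{winding function}. We have $\sup|w_\nu|\le\mathrm{const}\cdot\nu(M)$. Stokes' theorem on half-planes gives
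\begin{equation}\label{e.Stokes}
\int_\Sigma w_\nu\,d\xi=\int_M\xi(v)\,d\nu(v)\qquad\text{for every $1$-form $\xi$ on $\Sigma$.}
\end{equation}

If two oriented geodesics cross transversally, let $\theta\in(0,\pi)$ be the angle between their directions. For $\nu,\nu'\in\cM_0$, set
\begin{equation}\label{e.Lambda}
\Lambda(\nu,\nu')\coloneqq\frac1{2\pi}\left[\int_\Sigma w_\nu w_{\nu'}\,dA+\iint(\pi-\theta)\,d\hat\nu\,d\hat\nu'\right].
\end{equation}
The double integral runs over the ordered pairs of geodesics that cross at a point of a fixed Borel fundamental domain for $\Gamma$. The form $\Lambda$ is symmetric and bilinear, and $\Lambda(\nu,\nu)\ge0$.

\begin{remark}\label{r.examples}
Let $\iota(\nu)$ be the total mass of the ordered crossing pairs, that is, the self-intersection number of Bonahon \cite{Bonahon}. If $\nu$ is invariant under $v\mapsto-v$, then $w_\nu=0$ and $\Lambda(\nu,\nu)=\iota(\nu)/4$. Otherwise either side can be the larger one.

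For the oriented boundary of a proper geodesic subsurface, $\iota=0$ and $\Lambda>0$. Now take three simple closed geodesics in a one-holed torus that meet pairwise once and whose homology classes add up to zero. They bound two triangles with the same angles, on which $w=1$ and $w=-1$ respectively, and $w=0$ elsewhere. If $s$ is the angle sum of either triangle, then $2\pi\Lambda=2(\pi-s)+2s$. So $\Lambda=1$, while $\iota/4=3/2$.
\end{remark}

\subsection{The reduction}

\begin{proposition}[Central proposition]\label{p.central}
Every diffuse measure $\nu\in\cM_0$ satisfies
\[
\cE(\nu)^2\le4\pi^2|\chi|\,\Lambda(\nu,\nu).
\]
\end{proposition}

\begin{proposition}[Helicity formula]\label{p.helicity}
Let $X$ and $\Omega$ be as in Theorem~\ref{t.helicity}, and let $m$ be the measure $|\Omega|$. There is a linear bijection $\nu\mapsto\nu^*$ from the finite null-homologous $X$-invariant measures onto $\cM_0$ that preserves total entropy and diffuseness. After replacing $\Omega$ by $-\Omega$ if necessary, and writing $i_X\Omega=d\alpha$, we have
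\begin{equation}\label{e.helicity}
\int\alpha(X)\,d\nu=\Lambda(m^*,\nu^*)\qquad\text{for all such $\nu$.}
\end{equation}
\end{proposition}

\begin{proof}[Proof of the inequalities in Theorems~\ref{t.Reeb} and~\ref{t.helicity}]
The measure $m$ is diffuse. It is null-homologous, because $\kappa(X)\Omega=\kappa\wedge d\alpha$ is exact when $\kappa$ is closed. By Proposition~\ref{p.helicity}, we have $\cE(m^*)=hV$ and $\Lambda(m^*,m^*)=|\Hel(X,\Omega)|$. So Proposition~\ref{p.central} gives \eqref{e.main}. For a Reeb field, $V=|\Hel|=\vol(\alpha)$, and we obtain \eqref{e.Reeb}.
\end{proof}

\section{Linking numbers and helicity}\label{s.linking}

In this section we prove Proposition~\ref{p.helicity}.

\subsection{Continuity of the linking form}

\begin{lemma}\label{l.pencil}
If $\nu\in\cM_0$ is diffuse, then the geodesics through any given point of $\HH$ form a $\hat\nu$-null set. Consequently $w_\nu$ is continuous.
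\end{lemma}

\begin{proof}
Suppose that the geodesics through $x$ have positive measure. By Poincar\'e recurrence, almost all of them pass through another point of $\Gamma x$. Only countably many geodesics do so, and therefore $\hat\nu$ has an atom. Then a single orbit has positive $\nu$-measure. Since $\nu$ is finite, this orbit is periodic, a contradiction. Continuity of $w_\nu$ follows from \eqref{e.w} by dominated convergence.
\end{proof}

\begin{lemma}\label{l.continuity}
Let $\nu,\nu',\nu_n\in\cM_0$, with $\nu_n\to\nu'$ weakly. Assume either that $\nu$ is diffuse, or that $\nu$ is a link and $\nu'$ is diffuse. Then $\Lambda(\nu,\nu_n)\to\Lambda(\nu,\nu')$.
\end{lemma}

\begin{proof}
The functions $w_{\nu_n}$ are uniformly bounded and have mean zero. By \eqref{e.Stokes} they converge to $w_{\nu'}$ as distributions, hence weakly in $L^2$. So the first term of \eqref{e.Lambda} converges.

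For $v\in T^1\HH$, let $G(v)$ be the integral of $\pi-\theta$, with respect to $\hat\nu$, over the geodesics that cross the unit segment starting at $v$. This defines a bounded function on $M$. By Fubini's theorem, the double integral in $\Lambda(\nu,\nu')$ equals $\int G\,d\nu'$, and likewise for $\nu_n$. The function $G$ is continuous at $v$ whenever the geodesics through the two endpoints of the segment are $\hat\nu$-null.

If $\nu$ is diffuse, this holds for all $v$ by Lemma~\ref{l.pencil}. If $\nu$ is a link, it fails only when an endpoint lies on one of finitely many closed geodesics, and such vectors form a null set for the diffuse measure $\nu'$. In both cases $\int G\,d\nu_n\to\int G\,d\nu'$.
\end{proof}

\subsection{Linking numbers of closed geodesics}

Let $\psi$ be the Levi-Civita connection form on $M$. It restricts to the angle form on each fiber, it vanishes along $g_t$, and $d\psi=\pr^*dA$. We orient $M$ by $-\pr^*dA\wedge\psi$. The linking number $\lk(\gamma,\gamma')$ of two disjoint null-homologous links is the intersection number of $\gamma$ with a real $2$-chain bounded by $\gamma'$.

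\begin{lemma}\label{l.linking}
Let $\gamma,\gamma'\in\cM_0$ be links whose projections to $\Sigma$ have no common component. Then $\lk(\gamma,\gamma')=\Lambda(\gamma,\gamma')$.
\end{lemma}

\begin{proof}
Let $c$ range over the closed geodesics of $\gamma$, with weights $a_c$. The unit vectors based on $c$ form an immersed torus $T_c\subset M$. On it, let $\phi\in(0,2\pi]$ be the angle measured from the direction of $c$. Since $c$ is a geodesic, $\psi=d\phi$ on $T_c$.

Let $x$ be arclength along $c$, and let $y$ be the signed distance to $c$, positive on the left. Write $\delta_c=\delta(y)\,dy$. Regarding $w=w_\gamma$ as a function on $M$, we have $dw=\sum_ca_c\delta_c$. Our orientation is $dx\wedge d\phi\wedge dy$ along $T_c$, so the current $\delta(\phi)\,d\phi\wedge\delta_c$ is Poincar\'e dual to the orbit over $c$.

Choose a piecewise smooth real $2$-chain $D$ with boundary $\gamma'$, in general position with respect to $\gamma$ and the tori. The function $\pi-\phi$ on $T_c$ has differential $-d\phi+2\pi\delta(\phi)\,d\phi$. Stokes' theorem, applied on $D$ cut along the tori and on the curves $D\cap T_c$, gives
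\begin{align*}
\int_{\gamma'}w\,\psi&=\int_Dw\,\pr^*dA+\sum_ca_c\int_D\delta_c\wedge d\phi ,\\
\int_{\gamma'}(\pi-\phi)\,\delta_c&=\int_D\delta_c\wedge d\phi+2\pi\int_D\delta(\phi)\,d\phi\wedge\delta_c .
\end{align*}
The left-hand side of the first line is zero. Hence
\[
2\pi\lk(\gamma,\gamma')=\int_Dw\,\pr^*dA+\sum_ca_c\int_{\gamma'}(\pi-\phi)\,\delta_c .
\]

The multiplicity of the chain $\pr_*D$ is $w_{\gamma'}$ plus a constant. Since $w$ has mean zero, the first term equals $\int w_\gamma w_{\gamma'}\,dA$. In the second term, a crossing from right to left has $\phi=\theta$ and sign $+$. A crossing from left to right has $\phi=2\pi-\theta$ and sign $-$. So every crossing contributes $\pi-\theta$ times the product of the weights.
\end{proof}

\subsection{Proof of the helicity formula}

We use two published results.
\begin{itemize}
\item Every Anosov flow on the unit tangent bundle $M$ is topologically orbit equivalent to $g_t$ \cite{Ghys}.
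\item Normalized measures on periodic orbits are dense among the invariant probability measures of $g_t$ \cite{Sigmund}.
\end{itemize}

The second result has the following consequence.

\smallskip
\noindent$(*)$ \emph{Every $\nu\in\cM_0$ is a weak limit of links in $\cM_0$. These can be chosen to use none of finitely many given closed geodesics, in either direction.}
\smallskip

Indeed, approximate $\nu$ by multiples of periodic measures with periods tending to infinity. Their homology classes tend to zero. Cancel these classes by adding small positive multiples of finitely many fixed orbits, outside the forbidden set, whose classes positively span $H_1(M;\R)\cong H_1(\Sigma;\R)$.

\begin{proof}[Proof of Proposition~\ref{p.helicity}]
Let $f_t$ be the flow of $X$, and let $\Phi$ be a homeomorphism taking its oriented orbits to those of $g_t$. Write $\Phi(f_1x)=g_{\tau(x)}\Phi(x)$, where $\tau>0$ is the continuous time elapsed along the image orbit. For an $X$-invariant measure $\nu$, define $\nu^*$ by
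\[
\int u\,d\nu^*=\int\!\!\int_0^{\tau(x)}u(g_s\Phi(x))\,ds\,d\nu(x).
\]
This is the $g_t$-invariant measure with the same flux through corresponding cross-sections. The map $\nu\mapsto\nu^*$ is a linear homeomorphism for the weak topologies. It takes links to links with the same weights, and preserves diffuseness. It preserves $\cE$ by \eqref{e.Abramov}. It acts on homology classes by $\Phi_*$, since this is true on the dense set of links.

Orient the source of $\Phi$ so that $\Phi$ preserves orientation, and choose the sign of $\Omega$ to make it positive. Then $\Phi$ preserves linking numbers.

Let $\gamma$ be a null-homologous link of $X$, with components $c$ and weights $a_c$. Let $\vartheta_c$ be the polar angle in a tubular neighborhood of $c$. There is a closed $1$-form $\beta$ on the complement of $\gamma$ such that $\beta-\frac{a_c}{2\pi}d\vartheta_c$ is smooth near each $c$. To construct it, cut off the forms $\frac{a_c}{2\pi}d\vartheta_c$ and add them. The differential of the sum extends to a smooth $2$-form on $M$, which is exact because $\gamma$ is null-homologous. Then subtract a smooth primitive.

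As a current, $d\beta$ is Poincar\'e dual to $\gamma$. Therefore
\[
\int\beta(X)\,dm=\int_M\beta\wedge d\alpha=\int_\gamma\alpha ,
\qquad
\int\beta(X)\,d\gamma'=\lk(\gamma,\gamma')
\]
for every null-homologous link $\gamma'$ disjoint from $\gamma$. The function $\beta(X)$ is continuous off $\gamma$. It is also bounded: at distance $r$ from $c$ we have $|d\vartheta_c|=O(1/r)$, while the transverse component of $X$ is $O(r)$.

By $(*)$, choose null-homologous links $\gamma_n\to m$ such that Lemma~\ref{l.linking} applies to $\gamma^*$ and $\gamma_n^*$. Since $m$ gives no mass to $\gamma$, we obtain
\[
\int_\gamma\alpha=\lim_n\lk(\gamma,\gamma_n)=\lim_n\Lambda(\gamma^*,\gamma_n^*)=\Lambda(\gamma^*,m^*),
\]
where the last step is Lemma~\ref{l.continuity}. This is \eqref{e.helicity} for links. Both sides of \eqref{e.helicity} are continuous in $\nu$, the right-hand side by Lemma~\ref{l.continuity}. So the general case follows from $(*)$.
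\end{proof}

\section{Triangulations}\label{s.triangulations}

\subsection{Turns and parallel crossings}

Fix a diffuse measure $\nu\in\cM_0$ and a point $o\in\Sigma$. There is a geodesic triangulation of $\Sigma$ whose only vertex is $o$: take the Delaunay tessellation of the preimage of $o$ in $\HH$, and subdivide its cells equivariantly by diagonals. By Euler's formula, the number of triangles in $\Sigma$ is
\begin{equation}\label{e.N}
N=2|\chi|+2 .
\end{equation}
We work with the lifted triangulation of $\HH$. By Lemma~\ref{l.pencil}, almost every geodesic avoids the vertices, and almost no pair of geodesics has a common point on an edge. We discard these null sets.

A geodesic $c$ that meets a triangle $\Delta$ separates one vertex of $\Delta$ from the other two. Let $K_c\subset\Delta$ be the piece that contains this vertex. Put $\epsilon_c=+1$ if $K_c$ lies to the left of $c$, and $\epsilon_c=-1$ otherwise. We say that $c$ \emph{turns left} or \emph{turns right}, respectively.

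Two geodesics that cross inside $\Delta$ pass through at least one common side of $\Delta$. We call the crossing \emph{parallel} if they pass through it in the same direction. If there are two common sides, both give the same answer. Let $P$ be the $\hat\nu\otimes\hat\nu$-measure of the ordered pairs with a parallel crossing, modulo $\Gamma$.

The function $\one_{L(c)}-\epsilon_c\one_{K_c}$ is constant on $\Delta\smallsetminus c$. Hence there is a number $w_\Delta$ such that $w=w_\nu$ satisfies
\begin{equation}\label{e.local}
w=w_\Delta+\int\epsilon_c\one_{K_c}\,d\hat\nu(c)\qquad\text{on }\Delta ,
\end{equation}
where the integral is over the geodesics that meet $\Delta$.

\subsection{A combinatorial formula for the linking form}

\begin{proposition}\label{p.formula}
With the sum taken over the $N$ triangles of $\Sigma$,
\[
\Lambda(\nu,\nu)=\frac P2+\frac12\sum_\Delta w_\Delta^2-w(o)^2 .
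\]
\end{proposition}

\begin{proof}
By \eqref{e.local},
\begin{equation}\label{e.expand}
\begin{split}
\int_\Delta w^2\,dA={}&w_\Delta^2\area(\Delta)+2w_\Delta\int\epsilon_c\area(K_c)\,d\hat\nu(c)\\
&+\iint\epsilon_c\epsilon_{c'}\area(K_c\cap K_{c'})\,d\hat\nu(c)\,d\hat\nu(c').
\end{split}
\end{equation}
Each nonempty region here is a convex hyperbolic polygon, so its area is the sum of its exterior angles minus $2\pi$. Its corners are of three kinds.
\begin{itemize}
\item At a vertex of $\Delta$ with interior angle $a$, the exterior angle is $\pi-a$.
\item At a point $z$ where $c$ meets a side of $\Delta$, write the exterior angle of $K_c$ as $\frac\pi2+b$.
\item At a crossing of $c$ and $c'$, the exterior angle $\eta$ of $K_c\cap K_{c'}$ equals $\theta$ if $\epsilon_c=\epsilon_{c'}$, and $\pi-\theta$ otherwise.
\end{itemize}

We first collect the terms that contain $a$ or $b$. By \eqref{e.local}, a vertex of $\Delta$ contributes $-a\,w(o)^2$ to \eqref{e.expand}. The angles around $o$ add up to $2\pi$, so the total over all triangles is $-2\pi w(o)^2$.

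By \eqref{e.local} again, a pair $(c,z)$ contributes $2\epsilon_cb\,w(z)$, to be integrated over $c$. For either value of $\epsilon_c$, the number $\frac\pi2+\epsilon_cb$ is the exterior angle of $L(c)\cap\Delta$ at $z$. For the two triangles adjacent at $z$, these exterior angles add up to $\pi$. So the terms that contain $b$ cancel in pairs.

It remains to evaluate \eqref{e.expand} with every area replaced by the \emph{reduced area} $\area_0$, obtained by setting $a=b=0$. We have $\area_0(\Delta)=\pi$ and $\area_0(K_c)=0$. If $c$ and $c'$ do not cross in $\Delta$, then $K_c$ and $K_{c'}$ are nested or disjoint, and the pair contributes nothing.

Suppose that they cross. If they cut off the same vertex, then $K_c\cap K_{c'}$ is a quadrilateral of reduced area $\eta$. If they cut off different vertices, it is a triangle of reduced area $\eta-\pi$. This gives four cases:
\[
\begin{array}{c|c|c|c}
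\text{vertices cut off}&\epsilon_c\epsilon_{c'}&\text{crossing}&\epsilon_c\epsilon_{c'}\area_0(K_c\cap K_{c'})\\ \hline
\text{same}&+1&\text{parallel}&\theta\\
\text{same}&-1&\text{not parallel}&\theta-\pi\\
\text{different}&-1&\text{parallel}&\theta\\
\text{different}&+1&\text{not parallel}&\theta-\pi
\end{array}
\]
After adding the term $\pi-\theta$ from \eqref{e.Lambda}, a parallel crossing contributes $\pi$ and any other crossing contributes $0$. Therefore
\[
2\pi\Lambda(\nu,\nu)=\pi P+\pi\sum_\Delta w_\Delta^2-2\pi w(o)^2 .\qedhere
\]
\end{proof}

\section{The model inequality}\label{s.model}

Let $H(q)\coloneqq-q\log q-(1-q)\log(1-q)$. In the next lemma, think of strands ordered from left to right by $x$, where the strand at $x$ turns left with probability $q(x)$. Then $I$ counts the pairs of strands that exchange their order. The lemma is a continuous form of the Hardy--Ramanujan bound for partitions; compare \cite{Vershik}.

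\begin{lemma}\label{l.model}
Let $q\colon[0,\ell]\to[0,1]$ be measurable, and let
\[
I\coloneqq\iint_{x<x'}(1-q(x))\,q(x')\,dx\,dx' .
\]
Then, for every $t>0$,
\[
\int_0^\ell H(q(x))\,dx\le tI+\frac{\pi^2}{6t}.
\]
\end{lemma}

\begin{proof}
Let $x_0=\int_0^\ell q$, let $q_0=\one_{[0,x_0]}$, and let $r=|q-q_0|$. Then $H(q)=H(r)$. Since $q$ and $q_0$ have the same integral,
\[
I=\int_0^\ell x\,q\,dx-\frac{x_0^2}2=\int_0^\ell(x-x_0)(q-q_0)\,dx=\int_0^\ell|x-x_0|\,r\,dx .
\]
For all $s\in\R$ and $r\in[0,1]$ we have $H(r)\le sr+\log(1+e^{-s})$. Take $s=t|x-x_0|$ and integrate, using $\int_0^\infty\log(1+e^{-s})\,ds=\pi^2/12$.
\end{proof}

\section{Proof of the central proposition}\label{s.central}

Let $\nu\in\cM_0$ be diffuse and nonzero. The function $w_\nu$ is continuous and has mean zero, so we can choose $o$ with $w_\nu(o)=0$. For the triangulation of Section~\ref{s.triangulations}, Proposition~\ref{p.formula} then gives
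\begin{equation}\label{e.P}
P/2\le\Lambda(\nu,\nu).
\end{equation}
We will bound the entropy in terms of $P$, and then improve the constant by passing to covers.

\subsection{Coding}

Let $S$ be the set of unit vectors that are based on an edge and whose geodesics avoid $o$. It is the union of $3N$ sets $S_e$, where $e$ specifies a triangle and the side through which the vector enters it. Let $F$ be the return map to $S$ and $\nu_S$ the flux measure. On $S_e$, this measure is the restriction of $\hat\nu$ to the geodesics that cross a lift of the side $e$ in the given direction.

For $v\in S$, let $\epsilon(v)=\pm1$ be the turn made in the triangle that $v$ enters. Let $\cP$ be the finite partition of $S$ according to $e$ and $\epsilon$. It is a two-sided generator, because two geodesics of $\HH$ that traverse the same bi-infinite sequence of triangles stay at bounded distance and hence coincide. Define
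\[
y(v)\coloneqq-\sum_{n\ge1}\epsilon(F^{-n}v)\,3^{-n}.
\]
A turn and the side of exit determine the side of entry. So knowing $e$ and $y(v)$ is the same as knowing the $\cP$-itinerary of $v$ at all negative times.

Let $q_e(y)$ be the conditional probability of $\epsilon=+1$ on $S_e$, given $y$. By the Kolmogorov--Sinai theorem and \eqref{e.Abramov},
\begin{equation}\label{e.entropy}
\cE(\nu)=\sum_e\int_{S_e}H\big(q_e(y(v))\big)\,d\nu_S(v).
\end{equation}

\begin{lemma}\label{l.atoms}
The distribution of $y$ on $S_e$ has no atoms.
\end{lemma}

\begin{proof}
Suppose that a level set $B\subset S_e$ of $y$ has positive measure. Almost every $v\in B$ satisfies $F^kv\in B$ for arbitrarily large $k$. The common past of the points of $B$ is then periodic, say with least period $j$. For each such $k$, the itinerary of $v$ before time $k$ is a shift of this past, so it is $j$-periodic. Hence the whole itinerary is $j$-periodic, and $F^jv=v$. There are only countably many periodic orbits, so this contradicts the diffuseness of $\nu$.
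\end{proof}

\subsection{Counting crossings}

Let $I_e$ be the $\nu_S\otimes\nu_S$-measure of the pairs $(v,v')\in S_e\times S_e$ such that
\begin{equation}\label{e.inversion}
y(v)<y(v'),\qquad\epsilon(v)=-1,\qquad\epsilon(v')=+1 .
\end{equation}

\begin{lemma}\label{l.count}
$\sum_eI_e\le P/2$.
\end{lemma}

\begin{proof}
Lift a pair satisfying \eqref{e.inversion} to geodesics $c,c'$ that enter the same triangle $\Delta_0$ through the same side. Let $n\ge1$ be least with $\epsilon(F^{-n}v)\ne\epsilon(F^{-n}v')$. Both geodesics traverse the same triangles $\Delta_{-n},\dots,\Delta_0$, and they cross the edges between these triangles in the same direction. Since $y(v)<y(v')$, in $\Delta_{-n}$ the geodesic $c$ turns left and $c'$ turns right.

If they do not cross in $\Delta_{-n}$, then $c$ leaves it to the left of $c'$. This order persists through the intermediate triangles unless they cross there. If it persists up to $\Delta_0$, then they cross in $\Delta_0$, because $c$ turns right and $c'$ turns left. So they cross in one of these triangles, and the crossing is parallel.

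Two geodesics of $\HH$ cross at most once. Starting from the triangle that contains the crossing, we recover $\Delta_0$ as the first triangle that they enter through the same side and leave through different sides. The turns in $\Delta_0$ then tell which geodesic is $c$. Thus each unordered pair with a parallel crossing arises at most once, and the lemma follows.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Proposition~\ref{p.central}]
By Lemma~\ref{l.atoms}, the distribution function of $y$ carries the measure on $S_e$ to Lebesgue measure on an interval, and it preserves the order almost everywhere. In this coordinate, $I_e$ is the quantity $I$ of Lemma~\ref{l.model} for the function $q_e$. Summing over the $3N$ values of $e$ and using \eqref{e.entropy}, Lemma~\ref{l.count} and \eqref{e.P}, we get
\[
\cE(\nu)\le t\,\Lambda(\nu,\nu)+\frac{N\pi^2}{2t}\qquad\text{for all }t>0 .
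\]
Taking the infimum over $t$ and using \eqref{e.N} gives
\begin{equation}\label{e.almost}
\cE(\nu)^2\le4\pi^2\big(|\chi|+1\big)\,\Lambda(\nu,\nu).
\end{equation}

Now take a connected cover of $\Sigma$ of degree $n$. The measure $\hat\nu$ defines a diffuse null-homologous measure on its unit tangent bundle, whose winding function is the lift of $w_\nu$. The Euler characteristic and $\Lambda$ are multiplied by $n$. So is $\cE$, since the mass is multiplied by $n$ and finite extensions preserve entropy. Inequality \eqref{e.almost} for the cover reads
\[
n^2\cE(\nu)^2\le4\pi^2\big(n|\chi|+1\big)\,n\,\Lambda(\nu,\nu).
\]
Divide by $n^2$ and let $n\to\infty$.
\end{proof}

\section{Proof of the remaining statements}\label{s.additional}

\subsection{The equality case}

For a hyperbolic geodesic flow with its contact volume, $h=1$ and $V=|\Hel|=4\pi^2|\chi|$, so equality holds in \eqref{e.main}. Both sides of \eqref{e.main} are unchanged by time changes that keep $i_X\Omega$, and both are homogeneous of degree two in $\Omega$. The invariant volume is unique up to a constant, so equality holds for all time changes.

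For the converse we use two more published results.
\begin{itemize}
\item A H\"older potential for a transitive Anosov flow has a unique equilibrium state, which is ergodic and fully supported \cite{BR,FH}. By uniqueness, the pressure is differentiable along finite-dimensional linear families of such potentials, and its derivative is integration against the equilibrium state.
\item If the contact volume of a contact Anosov flow on a closed $3$-manifold has maximal entropy, then the flow is algebraic \cite{Foulon}.
\end{itemize}

\begin{proof}[End of the proofs of Theorems~\ref{t.Reeb} and~\ref{t.helicity}]
Assume equality in \eqref{e.main}, and keep the notation of Proposition~\ref{p.helicity}. Note that $\cE(m)>0$. Let $\nu$ be a diffuse null-homologous $X$-invariant measure. Apply Proposition~\ref{p.central} to $m^*+s\nu^*$ with $s>0$, and compare the terms of first order in $s$. By \eqref{e.helicity}, this gives
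\begin{equation}\label{e.first}
\cE(\nu)\le\int\alpha_1(X)\,d\nu,\qquad\text{where }\alpha_1\coloneqq\frac{4\pi^2|\chi|}{\cE(m)}\,\alpha ,
\end{equation}
with equality for $\nu=m$.

For a closed $1$-form $\kappa$, consider the pressure of the potential $-(\alpha_1+\kappa)(X)$. It depends only on the cohomology class of $\kappa$. It tends to $+\infty$ as this class tends to infinity, because the classes of the periodic orbits positively span $H_1(M;\R)$. Let $\kappa_0$ be a minimum point, and put $\alpha_2=\alpha_1+\kappa_0$.

The derivative of the pressure vanishes at $\kappa_0$, so the equilibrium state of $-\alpha_2(X)$ is null-homologous. It is diffuse, being ergodic and fully supported. By \eqref{e.first}, the pressure is at most $0$, and the value $0$ is attained by $m/V$. By uniqueness, every invariant probability measure $\nu$ satisfies
\begin{equation}\label{e.all}
\cE(\nu)\le\int\alpha_2(X)\,d\nu ,\qquad\text{with equality only for }\nu=m/V .
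\end{equation}
In particular, all these integrals are positive. Therefore, for large $T$, the form
\[
\alpha_3\coloneqq\frac1T\int_0^Tf_t^*\alpha_2\,dt
\]
satisfies $\alpha_3(X)>0$ everywhere. It differs from $\alpha_2$ by an exact form, since $i_Xd\alpha_2=0$.

Thus $\alpha_3$ is a contact form whose Reeb field is $X/\alpha_3(X)$. This field is Anosov, being a time change of $X$. Its invariant measures are the measures $\alpha_3(X)\,\nu$, with total entropy $\cE(\nu)$. By \eqref{e.all}, all of them have entropy at most $1$ after normalization, and the contact volume has entropy $1$. By Foulon's theorem, the Reeb flow of $\alpha_3$ is algebraic. This proves Theorem~\ref{t.helicity}.

Finally, $\alpha_3$ is a constant multiple of $\alpha$ plus a closed form. This gives the last assertion of Theorem~\ref{t.Reeb}.
\end{proof}

\subsection{The range of entropy and helicity}

\begin{proof}[Proof of Corollary~\ref{c.range}]
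The condition is necessary by Theorem~\ref{t.helicity}. Conversely, suppose that $0<h^2\le4\pi^2|\chi|H$. By \cite{EK}, or by taking a hyperbolic metric in the case of equality, there is a negatively curved metric whose contact form $\alpha$ satisfies $h(\alpha)^2\vol(\alpha)=h^2/H$. Let $\Omega=\alpha\wedge d\alpha/\vol(\alpha)$, and let $X$ be the Reeb field multiplied by $s=h/h(\alpha)$. Then $X$ has entropy $h$, and $|\Hel(X,\Omega)|=s^2/\vol(\alpha)=H$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AASS}
\textsc{Abbondandolo, A.; Alves, M.R.R.; Sa\u{g}lam, M.; Schlenk, F.} --
Entropy collapse versus entropy rigidity for Reeb and Finsler flows.
arXiv:2103.01144.

\bibitem{Abramov}
\textsc{Abramov, L.M.} --
On the entropy of a flow.
\textit{Dokl.\ Akad.\ Nauk SSSR} 128 (1959), 873--875.

\bibitem{Arnold}
\textsc{Arnold, V.I.} --
The asymptotic Hopf invariant and its applications.
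\textit{Selecta Math.\ Soviet.} 5 (1986), 327--345.

\bibitem{BW}
\textsc{Birman, J.S.; Williams, R.F.} --
Knotted periodic orbits in dynamical systems. I. Lorenz's equations.
\textit{Topology} 22 (1983), 47--82.

\bibitem{Bonahon}
\textsc{Bonahon, F.} --
The geometry of Teichm\"uller space via geodesic currents.
\textit{Invent.\ Math.} 92 (1988), 139--162.

\bibitem{BR}
\textsc{Bowen, R.; Ruelle, D.} --
The ergodic theory of Axiom A flows.
\textit{Invent.\ Math.} 29 (1975), 181--202.

\bibitem{BP}
\textsc{Burns, K.; Paternain, G.P.} --
Anosov magnetic flows, critical values and topological entropy.
\textit{Nonlinearity} 15 (2002), 281--314.

\bibitem{CS}
\textsc{Coles, S.; Sharp, R.} --
Helicity, linking and the distribution of null-homologous periodic orbits for Anosov flows.
\textit{Nonlinearity} 36 (2023), 21--58.

\bibitem{Contreras}
\textsc{Contreras, G.} --
Average linking numbers of closed orbits of hyperbolic flows.
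\textit{J.\ London Math.\ Soc.} 51 (1995), 614--624.

\bibitem{DR}
\textsc{Dang, N.V.; Rivi\`ere, G.} --
Poincar\'e series and linking of Legendrian knots.
\textit{Duke Math.\ J.} 173 (2024), 1--74.

\bibitem{Dehornoy}
\textsc{Dehornoy, P.} --
Geodesic flow, left-handedness and templates.
\textit{Algebr.\ Geom.\ Topol.} 15 (2015), 1525--1597.

\bibitem{DLVY}
\textsc{De Simoi, J.; Leguil, M.; Vinhage, K.; Yang, Y.} --
Entropy rigidity for 3D conservative Anosov flows and dispersing billiards.
\textit{Geom.\ Funct.\ Anal.} 30 (2020), 1337--1369.

\bibitem{EK}
\textsc{Erchenko, A.; Katok, A.} --
Flexibility of entropies for surfaces of negative curvature.
\textit{Israel J.\ Math.} 232 (2019), 631--676.

\bibitem{FH}
\textsc{Fisher, T.; Hasselblatt, B.} --
\textit{Hyperbolic flows.}
European Mathematical Society, 2019.

\bibitem{Foulon}
\textsc{Foulon, P.} --
Entropy rigidity of Anosov flows in dimension three.
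\textit{Ergodic Theory Dynam.\ Systems} 21 (2001), 1101--1112.

\bibitem{FM}
\textsc{Freire, A.; Ma\~n\'e, R.} --
On the entropy of the geodesic flow in manifolds without conjugate points.
\textit{Invent.\ Math.} 69 (1982), 375--392.

\bibitem{Ghys}
\textsc{Ghys, \'E.} --
Flots d'Anosov sur les $3$-vari\'et\'es fibr\'ees en cercles.
\textit{Ergodic Theory Dynam.\ Systems} 4 (1984), 67--80.

\bibitem{Katok}
\textsc{Katok, A.} --
Entropy and closed geodesics.
\textit{Ergodic Theory Dynam.\ Systems} 2 (1982), 339--365.

\bibitem{LP}
\textsc{Lanzat, S.; Polyak, M.} --
Integrating curvature: from Umlaufsatz to $J^+$ invariant.
\textit{Topology Appl.} 160 (2013), 871--874.

\bibitem{Manning}
\textsc{Manning, A.} --
Curvature bounds for the entropy of the geodesic flow on a surface.
\textit{J.\ London Math.\ Soc.} 24 (1981), 351--357.

\bibitem{Sigmund}
\textsc{Sigmund, K.} --
On the space of invariant measures for hyperbolic flows.
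\textit{Amer.\ J.\ Math.} 94 (1972), 31--37.

\bibitem{Torkaman}
\textsc{Torkaman, T.} --
Entropy and self-intersection number of geodesic currents on compact hyperbolic surfaces.
arXiv:2604.05174.

\bibitem{Vershik}
\textsc{Vershik, A.M.} --
Statistical mechanics of combinatorial partitions, and their limit shapes.
\textit{Funct.\ Anal.\ Appl.} 30 (1996), 90--105.

\end{thebibliography}
\end{document}
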